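# Additive Approximations for APSP in Weighted Undirected Graphs: Exponentially Better Trade-offs

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $W_i$ be the $i$-th largest edge weight on a shortest path. Roditty and Sapir [FSTTCS'25] approximate all distances in a weighted undirected graph with additive error $2\sum_{i=1}^{k+1}W_i$ in $\tilde O(n^{2+1/(3k+2)})$ time. In every earlier purely additive algorithm known to us, the exponent exceeds $2$ by $\Omega(1/k)$, even for unweighted graphs.

We make this excess exponentially small. For every $L\ge1$, we obtain error
$$\min_{K\ge0}\Big\{2\sum_{i=1}^{K}W_i+(4L+5)W_{K+1}\Big\}$$
in $\tilde O(n^{2+2^{-\Omega(L)}})$ time. For fixed $\varepsilon>0$, this gives error $(2+\varepsilon)\sum_{i=1}^{k+1}W_i$ in $\tilde O(n^{2+2^{-\Omega(k)}})$ time. The $\varepsilon$ can be dropped when the weights have bounded ratio, and in particular for unweighted graphs. In $\tilde O(n^2)$ time, the error falls from $O(\log n)\cdot W_1$ to $O(\log\log n)\cdot W_1$.

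For arbitrary weights, we also obtain exactly the guarantee of Roditty and Sapir in $\tilde O(n^{2+1/(5k-O(\log k))})$ time. Our algorithms are randomized and use fast matrix multiplication.

## 1 Introduction

Let $G=(V,E,w)$ be an undirected graph with $n$ vertices, non-negative real weights and distances $\delta$. In **A**ll-**P**airs **A**pproximate **S**hortest **P**aths (*APASP*), a $+X$-APASP is a matrix $d$ with $\delta(u,v)\le d[u,v]\le\delta(u,v)+X$ for all $u,v$. Following Cohen and Zwick [CZ], $X$ may depend on the weights $W_1\ge W_2\ge\dots$ of the edges of a shortest $u$–$v$ path. If the path has fewer than $i$ edges, then $W_i=0$.

For unweighted graphs and $k\ge1$, Dor, Halperin and Zwick [DHZ] compute a $+2(k+1)$-APASP in $\tilde O(n^{2+1/(3k+2)})$ time. The main theorem of Roditty and Sapir [RS] gives a $+2\sum_{i=1}^{k+1}W_i$-APASP for weighted graphs in the same time. We call $\beta$ the *excess* of the runtime $\tilde O(n^{2+\beta})$. So far, fast matrix multiplication has changed the excess only by a constant factor.

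**Question 1.** *Can the excess decrease faster than $1/k$?*

We show that it can decrease exponentially. For arbitrary weights, this costs an extra $\varepsilon$ in the coefficient of the error, which leaves a second question.

**Question 2.** *Can the exact guarantee of [RS] be obtained faster for arbitrary weights?*

Here too the answer is positive. Table 1 lists our results. Throughout, $W$ is the ratio between the largest and the smallest positive weight, and $\tilde O$ hides factors polylogarithmic in $nW$.

| Approximation | Previous excess | Our excess | Reference |
|---|---|---|---|
| $+2\sum_{i=1}^{k+1}W_i$ | $\frac1{3k+2}$ | $\frac1{5k-O(\log k)}$ | Theorem 6.2 |
| $+2\sum_{i=1}^{k+1}W_i$ | $\frac1{3k+2}$ | $2^{-\Omega(k/\log 2W)}$ | Corollary 7.1 |
| $+(2+\varepsilon)\sum_{i=1}^{k+1}W_i$ | $\frac1{3k+2}$ | $2^{-\Omega(k/\log(2/\varepsilon))}$ | Corollary 7.1 |
| $+2(k+1)W_1$ | $\frac1{3k+2}$ | $O(1.11^{-k})$ | Theorem 5.4 |
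| $+2(k+1)$, unweighted | at least $\frac1{4k+3}$ | $O(1.32^{-k})$ | Theorem 5.4 |

**Table 1:** Our results for large $k$. The numerical constants use the bound $9/4$ on the matrix multiplication exponent. Any subcubic multiplication algorithm suffices for exponential decay.

The algorithm of [RS] is deterministic and combinatorial, and its runtime does not depend on $W$. Ours are Monte Carlo and algebraic. We do not obtain exponential decay with both the coefficient $2$ and unrestricted weights. Our gains are for large $k$; Claim 7.2 gives a slight gain for every $k\ge1$.

### 1.1 Related Work

The fastest previous $+2c$-APASP algorithms for unweighted graphs are due to Saha and Ye [SY] and to Jin, Kirkpatrick, Stawarz and Vassilevska Williams [JKSV]. Their runtimes are given by equations in the rectangular multiplication exponents (see [JKSV, Theorem 1.2] and the discussion after it). Even if multiplication took linear time, the resulting excesses would be $\frac1{4c-1}$ and $\frac1{3c+1}$. We beat both for every even error from $20$ on. For errors $20$, $24$ and $40$, our excess is below $\frac1{58}$, $\frac1{107}$ and $\frac1{1070}$, against $\frac1{39}$, $\frac1{47}$ and $\frac1{79}$.

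For weighted graphs, inserting the recent truly subcubic min-plus products [AV, EZ] into the known scheme raises the coefficient $3$ of $k$ only to about $3.014$ (Claim 7.2).

We build on several earlier ideas.

- The hierarchy of searches comes from [DHZ, CZ]. Charging errors to distinct edges comes from [CZ, RS].
- Multiplying matrices on clusters of constant diameter, and searching the sparse remainder, appears in [JKSV].
- Saha, Xu and Ye [SXY] batch the searches of many sources, using clusters with small neighbourhoods. This is the closest precedent for Lemma 5.1.
- Doubly exponential hierarchies are familiar from near-additive spanners [EP].
- Sampling vertices on a path, or next to it, follows Zwick [Zwi] and Woodruff [Woo].

Our contributions are the search of Lemma 5.1, its use to speed up the hierarchy, and the skipping argument of Lemma 6.1.

## 2 Toolkit

### 2.1 Basic graph notions

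We assume that $G$ is connected and $n$ is large. After contracting zero-weight edges and scaling, all weights lie in $[1,W]$. Arithmetic, comparison and rounding take unit time. Let $N=\lceil\log_2 n\rceil$. For a vertex or vertex set $Q$, let $\mathrm{ball}(Q,r)=\{z:\delta(z,Q)\le r\}$.

The estimate matrix $d$ is kept symmetric. Its entries only decrease, and they never fall below $\delta$.

For the analysis, we fix one shortest path for each pair before any random choice is made. We take a path minimizing the bound being proved, so the bound then holds for every shortest path. The subpath of $P$ between $a$ and $b$ is $P[a,b]$.

### 2.2 Pivots and ranks

Each vertex draws a uniform number in $[0,1]$. For each *level* $0\le i\le N$, let $S_i$ contain the vertices whose number is at most $c\ln n/2^i$, where $c$ is a large constant. Thus $V=S_0\supseteq\dots\supseteq S_N$.

The *pivot* $p_i(z)$ is a vertex of $S_i$ nearest to $z$. Let $H$ contain the auxiliary edges $(z,p_i(z))$, of weight $\delta(z,S_i)$. One Dijkstra search per level computes $H$.

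Let $E_i$ contain the $2^i$ lightest edges at each vertex, with ties broken in a fixed order. The *rank* of an edge is the least $i$ such that it lies in $E_i$. The rank of a vertex is the largest $i$ such that it lies in $S_i$. Vertices and edges are both called *elements*, and vertices have weight $0$.

**Observation 2.1.** *With high probability, the following hold for all levels $i$.*

1. *$|S_i|=\tilde O(n/2^i)$.*
2. *If $Q$ is a vertex or a subpath of a fixed path, and $\delta(Q,S_i)>r$, then $|\mathrm{ball}(Q,r)|<2^{i-1}$.*
3. *If $z$ is a vertex of an element $e$ of rank $i$, then $\delta(z,S_i)\le w(e)$.*

*Proof.* Item 1 is a Chernoff bound. Item 2 concerns $O(n^5)$ fixed sets, and a set of size at least $2^{i-1}$ misses $S_i$ with probability at most $n^{-c/2}$. Item 3 is trivial for vertices and for $i=0$. Otherwise $e\notin E_{i-1}$, so $|\mathrm{ball}(z,w(e))|\ge2^{i-1}$ and Item 2 applies. ∎

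We condition on this event from now on. The next lemma is a form of the neighbourhood lemma for weighted spanners [ABHKS].

**Lemma 2.2.** *Let $z_0,\dots,z_m$ be a shortest path whose edges weigh at most $\Delta$, and let $Q=\{z_1,\dots,z_m\}$. If $f$ of its edges are outside $E_i$, then $|\mathrm{ball}(Q,\Delta)|\ge(f-1)2^i/6$.*

*Proof.* List these edges in order as $(x_t,y_t)$, with weights $w_t$. For $t<f$, call $t$ an *ascent* if $w_t\le w_{t+1}$, and a *descent* otherwise. Assign $\mathrm{ball}(y_t,w_t)$ to an ascent and $\mathrm{ball}(x_{t+1},w_{t+1})$ to a descent. Each of these balls has at least $2^i$ vertices and lies in $\mathrm{ball}(Q,\Delta)$.

Let $t'\ge t+3$. If both are ascents, then
$$\delta(y_t,y_{t'})\ge w_{t+1}+w_{t+2}+w_{t'}>w_t+w_{t'}.$$
If both are descents, then
$$\delta(x_{t+1},x_{t'+1})\ge w_{t+1}+w_{t'}>w_{t+1}+w_{t'+1}.$$
In either case the two balls are disjoint. Hence each vertex lies in at most six of the $f-1$ balls. ∎

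### 2.3 Min-plus matrix multiplication

Fix a constant $\omega\in(2,3)$ such that $n\times n$ integer matrices can be multiplied in $O(n^\omega)$ operations. One may take $\omega=2.372$ [ADV+], or any $\omega>9/4$ [Ope, Pas]. The min-plus product of $n\times n$ matrices with entries in $\{0,\dots,M,\infty\}$ then takes $\tilde O(Mn^\omega)$ time [AGM].

The following lemma combines sparse covers [AP] with shifting of entries, as in [Cha, JKSV].

**Lemma 2.3.** *Let $S\subseteq V$ and $n^{-O(1)}\le\epsilon\le1$. In $\tilde O(|S|^\omega/\epsilon)$ time we can update $d$ so that*
$$d_{\rm new}[s,q]\le(1+\epsilon)\,d_{\rm old}[s,p]+d_{\rm old}[p,q]$$
*for all $s,p,q\in S$ with $d_{\rm old}[s,p]\le3nW$.*

*Proof.* For each power of two $R\in[1,6nW]$, form the graph on $S$ that joins $s$ and $p$ when $d_{\rm old}[s,p]\le R$. Repeatedly grow a breadth-first ball in the remaining graph, until one more layer at most doubles its size. Output the ball together with that layer as a cluster, and delete the ball without that layer. Every edge lies inside some cluster, and the cluster sizes sum to at most $2|S|$. Two vertices of a cluster are at distance at most $\Lambda=2(N+1)R$ in $G$.

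For a cluster $C$ and $q\in S$, let $m_q=\min_{p\in C}d_{\rm old}[p,q]$, and skip $q$ if this is infinite. For $s,p\in C$, define:

- $A[s,p]=d_{\rm old}[s,p]$ if this is at most $R$, and $\infty$ otherwise;
- $B[p,q]=\min\{d_{\rm old}[p,q]-m_q,\Lambda\}$.

Then $\delta(p,q)\le m_q+B[p,q]\le d_{\rm old}[p,q]$. Round $A$ and $B$ up to multiples of $\epsilon R/4$, compute their min-plus product, add $m_q$ to column $q$, and update $d$. This takes $\tilde O(|S||C|^{\omega-1}/\epsilon)$ time, which sums to the claimed bound.

For $s\ne p$, take $R$ with $R/2<d_{\rm old}[s,p]\le R$ and a cluster containing both. The rounding error is at most $\epsilon R/2\le\epsilon\,d_{\rm old}[s,p]$. The case $s=p$ is trivial. ∎

## 3 Overview

With $n/x$ sources and a time budget of $n^{2+\beta}$, Dijkstra's algorithm can scan $D=xn^\beta$ edges per vertex. When a shortest path uses an omitted edge, the classical algorithms detour through a nearby pivot, and so pass to $n/D$ sources. Each detour thus gains a factor $n^\beta$.

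We consider balls of twice the radius, and fix a constant $\rho>1$. If such a ball has more than $D^\rho$ vertices, a detour through it leaves only $n/D^\rho$ sources. Where the balls are smaller, the omitted edges can be covered by dense blocks. Matrix multiplication relaxes these blocks for all sources together, within the same budget. Each detour now takes $x$ to $(xn^\beta)^\rho$, so $O(\log(1/\beta))$ detours suffice. Section 5 develops this idea.

The longer detours cost twice an edge weight in each direction, so they cannot always be charged to distinct edges. Section 6 therefore keeps the classical detours, and skips long runs of them once the pivot sets are small.

## 4 Warm-up: additive $+2\sum_{i=1}^{N}W_i$-APASP

We first recover a bound of [CZ], in a framework used by all our algorithms.

> **Algorithm 1.** *Input:* $G$ and $\beta\in(0,1)$.
>
> Set $\tau=\lceil\beta N\rceil$. Initialize $d$ to $0$ on the diagonal, to the exact distance on $H$, and to $\infty$ elsewhere. Perform $8N$ *rounds* of three steps:
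>
> 1. For every level $i$ and $s\in S_i$, run Dijkstra from $s$ on $E_{i+\tau}\cup H\cup(\{s\}\times V)$ and update $d$. The edges $\{s\}\times V$ are weighted by $d$.
> 2. Perform an *algebraic step*, which is empty in this section.
> 3. Repeat Step 1.

Apart from Step 2, the runtime is $\tilde O(n^22^\tau)=\tilde O(n^{2+\beta})$.

Fix $u,v$ and their path $P$. An *anchor* is a pair $(a,i)$ consisting of a vertex of $P$ and a level. A *state* is a pair of anchors, one on the side of $u$ and one on the side of $v$, which may meet but do not cross. The initial state is $(u,0),(v,0)$. A state $(a,i),(b,j)$ is *terminal* if all edges of $P[a,b]$ lie in $E_{\max\{i,j\}+\tau}$.

A *move* replaces either anchor, say $(a,i)$, by $(a',i')$ with $a'\in P[a,b]$, and keeps the other anchor $(b,j)$. Write
$$s=p_i(a),\qquad s'=p_{i'}(a'),\qquad q=p_j(b),\qquad \lambda=\delta(a,S_i)+\delta(a,a')+\delta(a',S_{i'}).$$
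The move has *surcharge* $x$ if every round ensures
$$d_{\rm new}[s,q]\le d_{\rm old}[s',q]+\lambda+x. \tag{1}$$
Its *cost* is then $2\delta(a',S_{i'})+x$. A move to level $0$ costs only its surcharge.

**Lemma 4.1.** *If fewer than $8N$ moves, of total cost $X$, lead from the initial state to a terminal state, then the output satisfies $d[u,v]\le\delta(u,v)+X$.*

*Proof.* Define the *gap* of a state $(a,i),(b,j)$ as
$$d[p_i(a),p_j(b)]-\delta(a,S_i)-\delta(a,b)-\delta(b,S_j).$$
Gaps never increase. A terminal state has gap at most $0$ after one round, by the search from its pivot of higher level.

Consider a move. By (1) and $\delta(a,b)=\delta(a,a')+\delta(a',b)$, the gap of the earlier state after a round is at most the gap of the later state before that round, plus the cost. Apply this to the moves in reverse order. The gap of the initial state is $d[u,v]-\delta(u,v)$. ∎

**Lemma 4.2.** *The following moves are available.*

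- ***Exact move.** If all edges of $P[a,a']$ lie in $E_{j+\tau}$, the surcharge is $0$.*
- ***Product move.** If all edges of $P[a,a']$ lie in $E_{i'+\tau}$, and Step 2 ensures $d[s,q]\le(1+\epsilon)d[s,s']+d[s',q]$, the surcharge is $\epsilon\lambda$.*

*Proof.* In the first case, the search from $q$ contains the walk $q,s',a',\dots,a,s$. In the second, the search from $s'$ in Step 1 gives $d[s,s']\le\lambda$, and Step 2 gives (1). ∎

We now define the *chain* of $P$. Set $r_0=0$. For $t\ge1$, let $e_t$ be the first element of $P$ whose rank exceeds $r_{t-1}+\tau$. Here we scan from $u$ if $t$ is odd, and from $v$ if $t$ is even. Let $r_t$ be the rank of $e_t$, and let $a_t$ be its first vertex in that scan. The chain ends at $e_J$, when no further such element exists. Clearly $r_t\ge t\tau$ and $J\le N$.

All elements scanned before $e_t$ have rank at most $r_{t-1}+\tau<r_t$. Hence the chain appears along $P$ in the order
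$$e_1,e_3,e_5,\dots,e_6,e_4,e_2. \tag{2}$$
For $t\le t'$ of equal parity, let $P\langle t,t'\rangle$ be the portion of $P$ from $e_t$ to $e_{t'}$, inclusive.

A state is at *stage $t$* if two conditions hold:

- each anchor lies at its own end of $P$, or at a vertex $a_y$ of its own side with $y\le t$;
- the anchor on the side of $e_t$ has level $r_t$.

The initial state is at stage $0$, where $e_0$ counts as being on the side of $v$. Every state at stage $J$ is terminal.

**Lemma 4.3.** *Let $1\le t\le t'\le J$, with $t$ and $t'$ of equal parity. One exact move of cost at most $2w(P\langle t,t'\rangle)$ leads from stage $t-1$ to stage $t'$.*

*Proof.* Move the anchor on the side of $e_t$ to $(a_t,r_{t'})$. The edges passed have rank at most $r_{t-1}+\tau$, so the move is exact. By Observation 2.1,
$$\delta(a_t,S_{r_{t'}})\le\delta(a_t,a_{t'})+w(e_{t'})=w(P\langle t,t'\rangle).\qquad∎$$

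We call the case $t'=t$ a *plain step*. It costs at most $2w(e_t)$. Taking $J$ plain steps proves the following.

**Theorem 4.4** (cf. [CZ]). *Algorithm 1 computes a $+2\sum_{i=1}^{N}W_i$-APASP, whatever valid updates are made in Step 2.*

## 5 Additive $+\big(2\sum_{i=1}^{K}W_i+(4L+5)W_{K+1}\big)$-APASP

Set $\rho=2-\omega/3$. For unweighted graphs, set $\rho=4-\omega$ instead. We begin with a search that handles regions whose balls are small.

**Lemma 5.1 (batched search).** *Let $D\le Y$ be powers of two with $Y\le2D^\rho$ and $Y=O(n^{1/3})$. Let $\Delta\ge1$ and $0<\eta<1$. Let $U,Z\subseteq V$, where $|\mathrm{ball}(z,2\Delta)|\le Y$ for all $z\in Z$.*

*In $\tilde O(\eta^{-2}(n^2+|U|nD))$ time we can update $d$ so that*
$$d_{\rm new}[s,z_m]\le d_{\rm old}[s,z_0]+\delta(z_0,z_m)+\eta\Delta$$
*for every $s\in U$ and every shortest path $z_0,\dots,z_m$ with the following properties:*

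- *its edges weigh at most $\Delta$;*
- *the set $Q=\{z_1,\dots,z_m\}$ lies in $Z$ and satisfies $|\mathrm{ball}(Q,\Delta)|\le Y$.*

*For unweighted graphs, we take $\Delta=1$ and assume that the finite estimates are integers. The term $\eta\Delta$ then disappears, and the estimates remain integers.*

*Proof.* Let $h=Y/D$. Set $M=\lceil14h/\eta\rceil$, or $M=1$ in the unweighted case, and let $\sigma=\Delta/M$. In both cases, the choice of $\rho$ gives
$$M^2hD^\omega=O(\eta^{-2}D^3). \tag{3}$$

**Blocks.** An *arc* is an oriented edge of weight at most $\Delta$ whose head lies in $Z$. Scan the vertices $c\in Z$. While $c$ has at least $D$ unmarked in-neighbours, mark $D$ of them and call this set $A$. Let $B$ be the set of heads of all arcs leaving $A$. We call $(A,B)$ a *block* with centre $c$, and the arcs leaving $A$ its *block arcs*.

There are at most $n/D$ blocks. Since $A\subseteq\mathrm{ball}(c,\Delta)$ and $B\subseteq\mathrm{ball}(c,2\Delta)$, we have $|B|\le Y$. At the end, each vertex of $Z$ has fewer than $D$ entering arcs that are not block arcs. The construction takes $\tilde O(n^2)$ time.

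Build a directed graph $F$ from:

- all arcs that are not block arcs;
- all arcs whose edge lies in $E_{\log_2D}$;
- a new *hub* for each block, with a link of weight $\Delta$ from every vertex of $A$, and a link of weight $2\Delta$ to every vertex of $A\cup B$.

As $h\le2D$, the graph $F$ has size $O(nD)$. A hub stands for the centre of its block, so $F$ underestimates no distance.

**Jobs.** For each $s\in U$, run Dijkstra on $F$ with initial labels $d_{\rm old}[s,\cdot]$. Call the resulting labels $\pi$. Every arc $(a,b)$ satisfies $\pi(b)\le\pi(a)+3\Delta$. The same inequality holds for any two vertices of the same set $A$.

Let $R=3Y\Delta$. For an integer $x\ge0$, the *job* $(s,x)$ consists of the vertices with $\pi\in[xR,(x+2)R)$, together with the hubs of the blocks whose set $A$ contains such a vertex. We create only nonempty jobs. Every vertex or hub belongs to at most three jobs of $s$.

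Each job has its own labels, initially $\pi$ on vertices and $\infty$ on hubs. It runs in *ticks* $t=0,\dots,9YM$, with clock $c_t=xR+t\sigma$. Tick $t$ has two parts.

1. Continue Dijkstra's algorithm on the subgraph of $F$ induced by the job, settling all nodes with label at most $c_t$.
2. For each block, let $X$ be the set of vertices of $A$ settled in this tick. If $X\neq\emptyset$, issue a *request*. For every arc $(a,b)$ with $a\in X$ and $b$ in the job, the request lowers the label of $b$ to at most $c_t+\sigma\lceil w(a,b)/\sigma\rceil$.

Requests only offer labels greater than $c_t$. Hence each node is settled once, in the first tick whose clock reaches its final label. The last clock is $(x+3)R$, so all nodes are settled. Every label is an upper bound on the corresponding distance from $s$. At the end, we use the vertex labels to update $d[s,\cdot]$.

**Approximation.** Let $\ell$ denote the final labels of a job. An arc $(a,b)$ of $F$ inside the job satisfies $\ell(b)\le\ell(a)+w(a,b)$. A block arc inside the job satisfies $\ell(b)\le\ell(a)+w(a,b)+2\sigma$, since waiting for the tick and rounding the weight each lose less than $\sigma$. In the unweighted case neither loss occurs.

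Consider a path as in the statement, with $d_{\rm old}[s,z_0]$ finite. It has $m\le Y$ edges. By Lemma 2.2, at most $6h+1\le7h$ of them are missing from $F$. Let $z_y$ minimize $\pi$ on the path. All later vertices have $\pi$-values in $[\pi(z_y),\pi(z_y)+R]$, so a single job contains $z_y,\dots,z_m$. In that job,
$$\ell(z_m)\le\pi(z_y)+\delta(z_y,z_m)+14h\sigma\le d_{\rm old}[s,z_0]+\delta(z_0,z_m)+\eta\Delta.$$

**Runtime.** Run all jobs of all sources together, tick by tick. A priority queue lets each job skip the ticks in which it settles nothing. The work other than requests takes $\tilde O(|U|nD)$ time.

Within a job, the hub keeps the final labels of the vertices of $A$ within $3\Delta$ of each other. So a job issues $O(M)$ requests per block, and there are $O(|U|Mn/D)$ requests in total.

For each block, store $M$ Boolean $D\times Y$ matrices, one for each value of $\lceil w/\sigma\rceil$. Collect the requests of the same block and tick in groups of at most $D$. Stack the indicator vectors of their sets $X$, and multiply by the $M$ matrices. This serves a group in $\tilde O(MhD^\omega)$ time, including the label updates.

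Each block has at most one incomplete group per tick. The number of groups is therefore $O(|U|Mn/D^2+nhM)$. By (3), their total cost is
$$\tilde O\big(\eta^{-2}(|U|nD+nhD^3)\big).$$
The second term also covers building the matrices. Finally, $hD^3\le Y^3=O(n)$. ∎

Given $L\ge1$, let
$$\beta_L=\frac1{3(\rho+\rho^2+\dots+\rho^L)},\qquad \tau=\lceil\beta_LN\rceil,\qquad \eta=\frac1{8N}.$$
Set $g_0=0$. As long as $g_\ell<N/3$, define
$$\log_2D_\ell=\min\{g_\ell+\tau,\lceil N/(3\rho)\rceil\},\qquad g_{\ell+1}=\lceil\rho\log_2D_\ell\rceil,\qquad Y_\ell=2^{g_{\ell+1}}.$$
At each step, either $g_{\ell+1}\ge N/3$ or $g_{\ell+1}\ge\rho(g_\ell+\tau)$. So the sequence increases, and it reaches $N/3$ after $L'\le\min\{L,N\}$ steps. Also $D_\ell\le Y_\ell\le2D_\ell^\rho$ and $Y_\ell=O(n^{1/3})$.

> **Algorithm 2.** Run Algorithm 1 with $\beta=\beta_L$ and the following algebraic step.
>
> - For each $\ell<L'$ and each power $\Delta$ of $1+\eta$ in $[1,2W]$, apply Lemma 5.1 with $D_\ell$, $Y_\ell$, $U=S_{g_\ell}$ and $Z=Z_{\ell,\Delta}:=\{z:\delta(z,S_{g_{\ell+1}})>2\Delta\}$. For unweighted graphs, use only $\Delta=1$.
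> - For all $s,p,q\in S_{\lceil N/3\rceil}$, set $d[s,q]\leftarrow\min\{d[s,q],\,d[s,p]+d[p,q]\}$.

By Observation 2.1, the sets $Z_{\ell,\Delta}$ meet the hypothesis of Lemma 5.1. The algorithm offers a third kind of move.

**Lemma 5.2 (batched move).** *Suppose that the fixed anchor has level $j\ge g_\ell$. Suppose also that the edges of $P[a,a']$ weigh at most $\Delta$, and that all its vertices except possibly $a'$ lie in $Z_{\ell,\Delta}$. Then the move has surcharge $\eta\Delta$, or $0$ in an unweighted graph.*

*Proof.* Step 1 gives $d[q,a']\le d_{\rm old}[q,s']+\delta(a',S_{i'})$. By Observation 2.1, the set $Q=P[a,a']\setminus\{a'\}$ satisfies $|\mathrm{ball}(Q,\Delta)|\le Y_\ell$. Since $q\in S_{g_\ell}$, Lemma 5.1 applies to the path from $a'$ to $a$. Step 3 then adds the pivot edge $(a,s)$, which gives (1). ∎

**Lemma 5.3.** *For every $K\ge0$, Algorithm 2 gives*
$$d[u,v]\le\delta(u,v)+2\sum_{i=1}^KW_i+(4L+5)W_{K+1}.$$
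*In an unweighted graph, it gives $d[u,v]\le\delta(u,v)+4L+4$.*

*Proof.* Let $\theta=W_{K+1}$. If $K\ge N$ or $\theta=0$, Theorem 4.4 suffices. Otherwise, let $\Delta$ be the least power of $1+\eta$ that is at least $\theta$. Call an edge of $P$ *heavy* if it weighs more than $\theta$. There are at most $K$ heavy edges.

We construct moves in phases. One anchor $(b,j)$ is the *leader*, and initially it is $(v,0)$. While $j<N/3$, take $\ell$ with $g_\ell\le j<g_{\ell+1}$. Walk from the other anchor towards $b$, and stop at the first vertex $a'$ where one of these cases holds:

- **Case (a):** $a'=b$.
- **Case (b):** $\delta(a',S_{g_{\ell+1}})\le2\Delta$.
- **Case (c):** the next edge $e$ is heavy and has rank greater than $j+\tau$.

Bring that anchor to $a'$ by moves to level $0$. Every heavy edge on the way has rank at most $j+\tau$, and is passed by an exact move. Every maximal run of other edges is passed by a batched move, since all vertices before $a'$ lie in $Z_{\ell,\Delta}$.

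In Case (a), the state is now terminal and we stop. In Case (b), an exact move in place raises the anchor to level $g_{\ell+1}$, at cost at most $4\Delta$. In Case (c), it raises the anchor to the rank of $e$, at cost at most $2w(e)$, which we *charge* to $e$. The raised anchor becomes the leader.

Once $j\ge N/3$, at most two more moves are needed. If the state is not terminal, make an exact move of the other anchor to the first edge $e$ of rank greater than $j+\tau$, taking that rank as its level. Both anchors now have level at least $\lceil N/3\rceil$. If the state is still not terminal, let $e'$ be an edge of maximum rank between the anchors. Make a product move, with $\epsilon=0$, to an endpoint of $e'$ at the rank of $e'$. The state is now terminal. Charge these two moves to $e$ and $e'$.

We now add up the costs.

- The charged edges have strictly increasing ranks, so they are distinct. At most two of them are not heavy. The charges total at most $2\sum_{i\le K}W_i+4\theta$.
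- Case (b) occurs at most once for each $\ell$, and costs at most $4L'\Delta$ in total.
- The leader's level rises in each completed phase, so there are at most $N$ phases. No edge is passed twice, so there are at most $N+K\le2N$ batched moves. They cost at most $2N\eta\Delta$.

Since $\Delta\le(1+\eta)\theta$ and $L'\le\min\{L,N\}$, the last two items total at most
$$4L\theta+6N\eta(1+\eta)\theta\le(4L+1)\theta.$$
There are at most $4N+2$ moves, so Lemma 4.1 applies. In an unweighted graph, take $K=0$ and $\Delta=\theta=1$. Batched moves are then free, and the total is at most $4L+4$. ∎

**Theorem 5.4.** *For every $L\ge1$, with high probability, Algorithm 2 runs in $\tilde O(n^{2+\beta_L})$ time and computes an APASP with additive error at most*
$$\min_{K\ge0}\Big\{2\sum_{i=1}^KW_i+(4L+5)W_{K+1}\Big\}.$$
*Here $\beta_L\le\rho^{-L}/3$ with $\rho=2-\omega/3$. For unweighted graphs, the error is at most $4L+4$ and $\rho=4-\omega$.*

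*Proof.* Lemma 5.3 gives the approximation. There are $\tilde O(1)$ batched searches. Each takes $\tilde O(n^22^\tau)$ time, because $|S_{g_\ell}|D_\ell=\tilde O(n2^\tau)$. The updates over triples take $\tilde O(|S_{\lceil N/3\rceil}|^3)=\tilde O(n^2)$ time. ∎

As $\omega$ approaches $9/4$, the value $1/\beta_L$ approaches $15(1.25^L-1)$ for weighted graphs and $7(1.75^L-1)$ for unweighted graphs. Taking $K=0$ gives the last two rows of Table 1.

The hidden factors do not depend on $L$. Taking $L=\lceil\log_\rho N\rceil$ therefore gives a $+O(\log\log n)\cdot W_1$-APASP in $\tilde O(n^2)$ time.

## 6 Additive $+2\sum_{i=1}^{k+1}W_i$-APASP

We now keep the guarantee of [RS] unchanged. Let
$$\gamma=\frac{\omega-2}{\omega-1},\qquad g^*=\gamma N.$$

> **Algorithm 3.** Run Algorithm 1 with the following algebraic step. For every level $g\ge g^*$, apply Lemma 2.3 to $S_g$ with $\epsilon_g=2^{-(2g-g^*+2)}$.

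Every move has $\lambda\le3nW$. Hence product moves with $\epsilon=\epsilon_g$ are available whenever all three levels involved are at least $g$.

The next lemma passes a long run of the chain while paying for only five elements. If the relevant portions of $P$ are short, one long detour suffices. If they are long, one of their edges pays for the rounding error of a product.

**Lemma 6.1.** *Let $1\le t$ and $t+4\le t'\le J$, with $t$ and $t'$ of equal parity. Suppose that $r_t\ge g^*$ and $r_{t'}-g^*\le2(r_t-g^*)$. Then at most four moves lead from stage $t-1$ to stage $t'$. Their cost is at most twice the total weight of at most five distinct elements of $P\langle t,t'\rangle\cup P\langle t+1,t'-1\rangle$.*

*Proof.* Let $I$ be the set of edges in this union other than $e_t,e_{t+1},e_{t'-1},e_{t'}$.

**Case (a): $w(I)\le w(e_{t+1})+w(e_{t'-1})$.** By Lemma 4.3, a single move reaches stage $t'$. Its cost is at most
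$$2\big(w(e_t)+w(I)+w(e_{t'})\big)\le2\big(w(e_t)+w(e_{t+1})+w(e_{t'-1})+w(e_{t'})\big).$$

**Case (b): $w(I)>w(e_{t+1})+w(e_{t'-1})$.** Let $f$ be a heaviest edge of $I$. The vertices scanned before $e_{t'}$ avoid $S_{r_{t'}}$, and so do those scanned before $e_{t'-1}$. By Observation 2.1 with radius $0$, each of these two subpaths has fewer than $2^{r_{t'}}$ vertices. Therefore $w(I)\le2^{r_{t'}+1}w(f)$.

Take two plain steps, reaching the anchors $(a_t,r_t)$ and $(a_{t+1},r_{t+1})$. Then move the latter to $(a_{t'-1},r_{t'-1})$. The edges passed have rank less than $r_{t'-1}$, and all three levels are at least $r_t$. So this is a product move with
$$\epsilon=\epsilon_{r_t}\le2^{-(r_{t'}+2)},\qquad \lambda\le2w(e_{t+1})+w(I)+w(e_{t'-1})\le3w(I).$$
Its surcharge is at most $\frac32w(f)$. The state is now at stage $t'-1$, and one more plain step reaches stage $t'$. The total cost is at most
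$$2\big(w(e_t)+w(e_{t+1})+w(e_{t'-1})+w(e_{t'})+w(f)\big).\qquad∎$$

**Theorem 6.2.** *Let $\beta\in(0,1)$ and $\kappa=\lceil\gamma/\beta\rceil+6\lceil\log_2(1/\beta)\rceil$. With high probability, Algorithm 3 computes a $+2\sum_{i=1}^{\kappa}W_i$-APASP in $\tilde O(n^{2+\beta})$ time.*

*In particular, for every sufficiently large fixed $k$, a $+2\sum_{i=1}^{k+1}W_i$-APASP can be computed in $\tilde O\big(n^{2+\frac1{5k-O(\log k)}}\big)$ time.*

*Proof.* Since $r_t>t\tau$ for $t\ge1$, at most $\lceil\gamma/\beta\rceil$ chain elements have rank at most $g^*+\tau$. Pass them by plain steps.

Divide the remaining chain elements into groups, according to the integer $x\ge0$ for which $r_t-g^*\in(2^x\tau,2^{x+1}\tau]$. There are at most $\lceil\log_2(1/\beta)\rceil$ groups, each consisting of consecutive indices. Pass a group of at most four elements by plain steps. Pass a larger group by Lemma 6.1, followed by one plain step if its size is even. Each group is charged to at most six elements.

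By (2), the portions of $P$ used by different applications of Lemma 6.1 are disjoint. They also contain no element passed by a plain step outside those applications. So all charged elements are distinct, and the total cost is at most $2\sum_{i=1}^\kappa W_i$. There are at most $J\le N$ moves, and Lemma 4.1 gives the approximation.

The product at level $g$ takes $\tilde O(2^{\omega(N-g)+2g-g^*})$ time. This exponent decreases with $g$, and at $g=g^*$ it equals $\omega N-(\omega-1)g^*=2N$. So the algebraic steps take $\tilde O(n^2)$ time.

For the last statement, choose $1/\beta=(k-6\lceil\log_2(k/\gamma)\rceil)/\gamma$, so that $\kappa\le k$. With $\omega=9/4+1/k$, we have $1/\gamma=5-O(1/k)$. ∎

The older bound $\omega=2.372$ already gives $1/\gamma>3.68$. With the bound $9/4$, the logarithmic term means that Theorem 6.2 overtakes [RS] at about $k=140$.

## 7 Further trade-offs

We first restate Theorem 5.4 in the form used by [RS].

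**Corollary 7.1.** *Let $T\ge1$ and $k\ge9T$ be integers, and let $0<\varepsilon\le1$. With high probability, in $\tilde O(n^{2+2^{-\Omega(k/T)}})$ time we can compute:*

1. *a $+(2+\varepsilon)\sum_{i=1}^{k+1}W_i$-APASP, if $T\ge1+\log_2(1/\varepsilon)$;*
2. *a $+2\sum_{i=1}^{k+1}W_i$-APASP, if $T\ge\log_2W$.*

*Proof.* Apply Theorem 5.4 with $L=\lfloor(k/T-5)/4\rfloor$. Let $C=4L+5$, so that $TC\le k$.

Suppose that $W_{(t+1)C+1}\ge W_{tC+1}/2$ for some $0\le t<T$. For $K=tC$, we then have $CW_{K+1}\le2\sum_{i=K+1}^{K+C}W_i$. The error is at most $2\sum_{i=1}^{k+1}W_i$.

Otherwise, the weight drops by more than half at each of these $T$ steps. Take $K=TC$. In Item 1,
$$CW_{K+1}\le2^{1-T}\,CW_{C+1}\le\varepsilon\sum_{i=1}^{C}W_i.$$
In Item 2, $W_{K+1}<2^{-T}W\le1$, so $W_{K+1}=0$. ∎

Since $\sum_iW_i=\delta(u,v)$, Item 1 also gives the near-additive guarantee $d[u,v]\le(1+\varepsilon)\delta(u,v)+2\sum_{i=1}^{k+1}W_i$ studied in [SY], with exponentially small excess.

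Finally, we record the direct effect of subcubic min-plus multiplication. The min-plus product of two real $n\times n$ matrices can be computed exactly in $O(n^{3-\zeta})$ time for $\zeta=0.007$ [EZ, Theorem 1.1]. The following is a routine substitution into the scheme of [DHZ, RS], included to cover small $k$.

**Claim 7.2.** *For every fixed $k\ge1$, with high probability, a $+2\sum_{i=1}^{k+1}W_i$-APASP can be computed in $\tilde O(n^{2+\beta})$ time, where*
$$\beta=\frac{1-\zeta}{3k+2-\zeta(k+2)}<\frac1{3k+2}.$$

*Proof.* As the algebraic step, compute the exact min-plus product of the $S_{(k-1)\tau}\times S_{(k+2)\tau}$ and $S_{(k+2)\tau}\times S_{k\tau}$ submatrices of $d$. Splitting it into square products, this takes
$$\tilde O\big(n^{3-(3k+1)\beta-\zeta(1-(k+2)\beta)}\big)=\tilde O(n^{2+\beta})$$
time.

If $J\le k+1$, plain steps suffice. Otherwise, take $k$ plain steps, so that the anchors have levels at least $(k-1)\tau$ and $k\tau$. An element $e$ of maximum rank in $P$ lies between the anchors and has rank at least $(k+2)\tau$. A product move to $e$ at its rank, with $\epsilon=0$, costs at most $2w(e)$ and reaches a terminal state. We have charged $k+1$ distinct elements. ∎
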